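\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{definition}[lem]{Definition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
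\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bs}{\mathbf{s}}

\begin{document}
\title[The congruence subgroup problem for moduli of shtukas]{The congruence subgroup problem for proper moduli spaces of $\cD$-shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that every finite \'etale covering of a proper moduli space of $\cD$-shtukas is dominated by a covering defined by level structures. This determines the full \'etale fundamental group of these spaces, including its $p$-part. The main tool is a Lefschetz theorem for the basic locus.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Serre's congruence subgroup problem, applied to a Shimura variety, asks whether its finite \'etale coverings all come from level structures. The answer is negative for Shimura curves and positive for Hilbert modular surfaces, \cite{Serre}. This paper answers the same question for the proper moduli spaces of shtukas attached to division algebras over function fields. Their fundamental group is not given in advance as the completion of an arithmetic group, and it has large pro-$p$ subgroups, where $p$ is the characteristic.

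Let $X$ be a smooth projective geometrically connected curve over $\FF_q$, with function field $F$ and ring of adeles $\A$. Let $D$ be a central division algebra over $F$ of dimension $n^2\geq 4$, let $\cD$ be a maximal $\cO_X$-order in $D$, and put $G=\SL_1(D)$. Fix dominant coweights $\mu_1,\ldots,\mu_m$ of $\GL_n$, not all central, whose degrees add up to $0$. For a nonempty finite closed subscheme $N\subset X$, let $\Sht_N$ be the stack of $\cD$-shtukas with level-$N$-structure and with $m$ legs, bounded by the $\mu_i$. We take the legs to be pairwise distinct, and disjoint from $N$ and from the ramification locus of $D$; this defines an open subset $X_N^{(m)}\subset X^m$. Our standing hypothesis is the following.
\vspace{0.1in}

($\ast$) The substacks of $\Sht_N$ of fixed degree are proper over $X_N^{(m)}$.
\vspace{0.1in}

Lau, \cite{Lau}, Theorem A, characterized ($\ast$) in terms of the local invariants of $D$. For given $\mu_i$, it holds as soon as $D$ stays a division algebra at sufficiently many places. For $n=2$ and Drinfeld's coweights $(1,0)$, $(0,-1)$, it holds for every quaternion algebra ramified at four or more places.

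Let $M_N$ be the part of the geometric generic fibre of $\Sht_N$ on which the determinant takes a fixed value. It is a normal proper variety, smooth if the $\mu_i$ are minuscule. The limit $M_\infty=\varprojlim M_N$ carries an action of $G(\A)$, and it is a torsor over $M_N$ under the principal congruence subgroup $K_N\subset G(\A)$ of level $N$.

\begin{thmA} The scheme $M_\infty$ is connected and simply connected. In other words, the monodromy of the level structures is an isomorphism
\[
\pi_1^{\text{\rm \'et}}(M_N)\cong K_N\ .
\]
\end{thmA}

One may also put the legs at a point $\xi=(\xi_1,\ldots,\xi_m)$ of $X_N^{(m)}(\overline{\FF}_q)$. Fixing the determinant again gives a variety $M_{N,\xi}$ over $\overline{\FF}_q$. Let $K_N^{\xi}$ be the image of $K_N$ in the adelic group away from the places below $\xi_1,\ldots,\xi_m$.

\begin{thmB} Assume that each $\mu_i$ is $(1,0,\ldots,0)$ or $(0,\ldots,0,-1)$, and that the $\xi_i$ lie over pairwise distinct places of $F$. Then $M_{N,\xi}$ is connected and
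\[
\pi_1^{\text{\rm \'et}}(M_{N,\xi})\cong K_N^{\xi}\ .
\]
\end{thmB}

The next statement shows that these spaces have nothing like the $\ell$-adic local systems attached to algebraic representations on a Shimura variety.

\begin{thmC} Let $\ell\neq p$, and let $M$ be $M_N$ or any $M_{N,\xi}$. Then $\pi_1^{\text{\rm \'et}}(M)$ is infinite, but every lisse $\overline{\mathbb{Q}}_\ell$-sheaf on $M$ has finite monodromy.
\end{thmC}

For example, this applies to the smooth projective surfaces over $\overline{\FF}_q$ attached to the quaternion algebras above. All finite \'etale coverings of these surfaces have first Betti number $0$.

To prove Theorem A, we specialize all legs to geometric points over a single place $x$, far apart from each other in their Frobenius orbit. Such tuples are Zariski dense in $X^m$. Hence any given covering of $M_N$ has good reduction at one of them, for almost all $x$, whatever its degree. In the special fibre we use the following result. Let $\Lambda\subset G(F)$ be the congruence subgroup of level $N$ of the group of elements that are integral away from $x$. It is a cocompact lattice in $G(F_x)\cong\SL_n(F_x)$.

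\begin{thmD} Assume that $\xi_1,\ldots,\xi_m$ lie over the same place $x$, in this cyclic order and sufficiently far apart in their Frobenius orbit. Let $B\subset M_{N,\xi}$ be the basic locus. Then $B$ is connected, $\pi_1^{\text{\rm \'et}}(B)$ is the profinite completion of $\Lambda$, and the map $\pi_1^{\text{\rm \'et}}(B)\to\pi_1^{\text{\rm \'et}}(M_{N,\xi})$ is surjective.
\end{thmD}

The surjectivity is proved in a stronger form, which allows arbitrary level at $x$. We deduce that every covering of $M_\infty$ is equivariant under $G(F_x)$ for almost all $x$. This reduces Theorem A to the congruence subgroup property for $G$ over a semilocal ring, which is known by work of Prasad and Rapinchuk, \cite{PR}.

\begin{rem} No congruence subgroup property for $\Lambda$ is used. For $n=2$ the group $\Lambda$ is free, so that this property fails.
\end{rem}

The $\ell$-adic cohomology of moduli spaces of $\cD$-shtukas was studied by Lafforgue, \cite{Lafforgue}, Ng\^o, \cite{Ngo}, and Lau, \cite{LauThesis}. Their results concern congruence coverings and coefficients of characteristic $0$. As far as we know, the fundamental group had not been determined in any case. That it should be governed by the basic locus goes back to Ihara's work on modular curves, \cite{Ihara}. Descending through a stratification to its one-dimensional strata is Oort's method for proving connectedness, \cite{Oort}. We stratify a flag bundle, as Ekedahl and van der Geer do in \cite{EvdG}, and our proof that the strata are affine is a variant of the argument of Deligne and Lusztig, \cite{DL}, Section 9. To deal with deep level at $x$, we follow Scholze, \cite{Scholze}, Section 5, in pushing sheaves down to the model without level at $x$ and taking nearby cycles there.

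\begin{rem} The hypothesis ($\ast$) is used in an essential way. We prove nothing about non-proper stacks of shtukas, in particular nothing for split groups.
\end{rem}

Section 2 recalls the moduli spaces and chooses the reductions. Section 3 constructs a stratification with affine strata, and Section 4 derives the connectedness theorem from it. The basic locus is analyzed in Section 5, which ends with the proof of Theorem D. Theorem A is proved in Section 6, and Theorems B and C in Section 7.

\begin{rem} We write $k=\overline{\FF}_q$ and fix a prime $\ell\neq p$. A \emph{covering} is always finite \'etale. We freely replace schemes by their perfections, which does not change the \'etale site.
\end{rem}

\section{The moduli spaces and their reductions}

For an $\FF_q$-scheme $T$, let $\sigma$ be the $q$-Frobenius of $T$, and also the induced endomorphism of $X\times T$. A $T$-point of $\Sht_N$ consists of legs $(x_1,\ldots,x_m)\in X_N^{(m)}(T)$, a locally free right $\cD\boxtimes\cO_T$-module $\cE$ of rank one, an isomorphism
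\[
\Phi:\sigma^\ast\cE\dashrightarrow\cE
\]
away from the legs whose relative position at $x_i$ is at most $\mu_i$, and a $\Phi$-invariant trivialization of $\cE$ on $N\times T$. The reduced norm turns this into a shtuka of rank one with level-$N$-structure, which we call the determinant.

We use the following standard facts, cf. \cite{Lafforgue}, Chapter I, \cite{Ngo}, \cite{Lau}. The transition maps between different levels are finite \'etale torsors. In each degree, $\Sht_N$ is an algebraic space for $N$ large, and the space of determinants is finite \'etale over $X_N^{(m)}$. Locally for the \'etale topology, $\Sht_N$ is the product of $X_N^{(m)}$ and the Schubert varieties $\mathrm{Gr}_{\leq\mu_i}$. In particular, it is flat over $X_N^{(m)}$, with normal geometric fibres.

Let $\Omega$ be an algebraic closure of the function field of $X_k^m$. Fix a determinant over $\Omega$ with level structures at all places, and let $M_N$ be the corresponding fibre of $\Sht_N$. The group $G(\A)$ acts on $M_\infty$ by Hecke operators. It is enough to prove our results for large $N$, so we assume that $M_N$ and its specializations are algebraic spaces; for small $N$, the fundamental groups are those of stacks.

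Put $\cO=k[[t]]$, and let $\overline{K}$ be an algebraic closure of its fraction field.

\begin{definition} A \emph{reduction} of $M_N$ is a $k$-morphism $\Spec\cO\to X_{N,k}^{(m)}$ that sends the generic point to the generic point, together with a compatible embedding $\Omega\subset\overline{K}$. Let $(\xi_1,\ldots,\xi_m)$ be the image of the closed point. We speak of a \emph{reduction at the place $x$} if all $\xi_i$ lie over $x$ and
\[
\xi_{i+1}=\sigma^{g_i}\xi_i\quad (i\in\mathbb{Z}/m\mathbb{Z})\ ,\qquad g_i\geq 1\ ,\qquad g_1+\ldots+g_m=\deg x\ .
\]
Its \emph{gap} is the minimum of the $g_i$.
\end{definition}

For any reduction, the determinant extends to $\cO$, with its level structures away from the $\xi_i$. We get a proper flat model $\cM=\cM_N$ over $\cO$, with normal special fibre $M_s$ and geometric generic fibre $M_N\otimes_\Omega\overline{K}$. By properness, the latter has the same coverings as $M_N$, and we denote it by $M_N$ as well. By \cite{SGA1}, Expos\'e X, coverings of $\cM$ and of $M_s$ are equivalent, and the restriction of coverings from $\cM$ to $M_N$ is fully faithful.

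\begin{lem}\label{GoodReduction} Let $Y\to M_N$ be a covering and let $g\geq 1$. For all but finitely many places $x$, there is a reduction at $x$ with gap at least $g$ such that $Y$ extends to a covering $\cY\to\cM$.
\end{lem}

\begin{proof} Spread out $Y\to M_N$ over a smooth connected $k$-scheme $U$ with function field in $\Omega$, quasi-finite and dominant over $X_{N,k}^{(m)}$. The image of $U$ contains the complement of a proper closed subset $Z\subset X_k^m$. By induction on $m$, there is a constant $c$ such that $Z$ contains no product $S_1\times\cdots\times S_m$ of sets with more than $c$ elements each.

If $\deg x$ is large, we can find $m$ consecutive arcs $S_1,\ldots,S_m$ in the Frobenius orbit over $x$, each of length more than $c$, separated by distances at least $g$. Some point of their product lifts to a point $u\in U(k)$. Send a system of local coordinates at $u$ to algebraically independent elements of $tk[[t]]$. This defines a map $\Spec\cO\to U$ with the required properties.
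\end{proof}

\section{An affine stratification}

In this section and the next two, fix a reduction at a place $x$, with uniformizer $\varpi$. By Morita equivalence, the completions of $\cE$ and $\sigma^\ast\cE$ along $\xi_i\times M_s$ have the form $L_i^{\oplus n}$ and $L_i^{\prime\oplus n}$, for locally free $\cO_{M_s}[[\varpi]]$-modules $L_i$, $L_i^\prime$ of rank $n$. The map $\Phi$ identifies $L_i^\prime[\varpi^{-1}]$ with $L_i[\varpi^{-1}]$. As there is no leg between $\xi_i$ and $\xi_{i+1}$, it also gives isomorphisms
\begin{equation}\label{Transport}
L_{i+1}^\prime\cong(\sigma^{g_i})^\ast L_i\ .
\end{equation}

Let $\pi:V\to M_s$ be the product of flag bundles which parametrizes, for every $i$, a complete lattice chain
\[
L_i=L_{i,0}\subset L_{i,1}\subset\cdots\subset L_{i,n}=\varpi^{-1}L_i\ .
\]
Through \eqref{Transport}, we also get chains $L_{i,\bullet}^\prime$. The relative position $w_i$ of $L_{i,\bullet}$ and $L^\prime_{i,\bullet}$ lies in the finite subset $\bigcup_{\lambda\leq\mu_i}S_n\lambda S_n$ of the extended affine Weyl group. The maximal length in this subset is $\dim\mathrm{Gr}_{\leq\mu_i}+\binom n2$. We obtain locally closed strata $V_w$, indexed by $w=(w_1,\ldots,w_m)$. Let $V^{(a)}$ be the union of the strata for which the lengths of the $w_i$ add up to at most $a$. It is closed, and $V^{(d)}=V$ for $d=\dim V$.

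For a vector bundle $\cF$ on $X\times V$, let $\theta(\cF)\in\mathrm{Pic}(V)_{\mathbb{Q}}$ be the class of $\det R\Gamma(X,\cF)^{-1}$. Put
\[
\theta=\theta(\sigma^\ast\cE)=q\,\theta(\cE)\ ,\qquad e_{i,j}=-n\,[\det(L^\prime_{i,j}/L^\prime_{i,0})]\quad (0\leq j\leq n)\ .
\]
Then $e_{i,0}=0$, and $e_{i,n}=0$ because the determinant is fixed.

\begin{lem}\label{Ample} Let $c_{i,j}$, for $1\leq j\leq n-1$, be positive rational numbers with $\sum_jc_{i,j}<1$ for all $i$. Then $\theta+\sum_{i,j}c_{i,j}e_{i,j}$ is ample on $V$.
\end{lem}

\begin{proof} For $J=(j_1,\ldots,j_m)\in\{0,\ldots,n-1\}^m$, let $\cF_J\supset\sigma^\ast\cE$ be the $\cD$-module obtained by replacing each $L_i^\prime$ by $L^\prime_{i,j_i}$. Then $\theta(\cF_J)=\theta+\sum_ie_{i,j_i}$. The class in question is a combination of all the $\theta(\cF_J)$ with positive coefficients. It is therefore enough to show that they are nef and that their sum is ample.

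Choose a place $o\neq x$ outside $N$ at which $D$ splits. For large $r$, $r^\prime$, we have a subbundle
\[
H^0(X,\cF_J(ro))\subset\cF_J(ro)/\cF_J(-r^\prime o)\ .
\]
A level structure at $(r+r^\prime)o$ trivializes the right hand side. On a covering of $V$, we thus get a morphism to a Grassmannian under which $\cO(1)$ pulls back to $\theta(\cF_J)$. Hence these classes are nef. If their sum is not ample, the product of the morphisms is not finite. Then there is an irreducible curve $C\subset V$ on which all $\theta(\cF_J)$ have degree $0$.

In this case, for all $r$ and $r^\prime$, the morphisms are constant on the connected components of the preimage of $C$. Choose a compatible system of such components. Any two $k$-points of $C$ then have trivializations on the formal neighborhood of $o$ for which the subspaces
\[
H^0(X_k\setminus o,\cF_J)\subset D_o\widehat{\otimes}k
\]
agree for all $J$. These subspaces determine the $\cD$-modules $\cF_J$ and the inclusions between them. They also determine $\Phi$, which is induced by $1\otimes\sigma$. So all points of $C$ give isomorphic shtukas with flags. This is impossible, as a shtuka has only finitely many level-$N$-structures.
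\end{proof}

\begin{prop}\label{Affine} There is a constant $g_0$, depending only on $n$ and the $\mu_i$, such that all strata $V_w$ are affine if the gap is at least $g_0$.
\end{prop}

\begin{proof} Consider first the affine flag variety of chains $L^\prime_\bullet$ in $k((\varpi))^n$. Let $L_\bullet$ be the standard chain and $I$ its stabilizer. In terms of relative determinants, define
\[
\mathcal{A}=\det(L_0^\prime:L_0)^{-(n+1)}\otimes\bigotimes_{j=1}^{n-1}\det(L_j^\prime:L_0)^{-1}\ .
\]
This is an ample $I$-equivariant line bundle. Choose $r\geq1$ such that, on each of the finitely many Schubert varieties that occur, $\mathcal{A}^r$ has a nonzero section vanishing on the boundary of the open cell. The group $I$ acts on the space of such sections through a connected solvable algebraic group. So we may choose the section to be an eigenvector of $I$, and then it vanishes nowhere on the open cell. These choices do not depend on $x$.

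Pull back the sections for $w_1,\ldots,w_m$ to the reduced closed subspace $V_{\leq w}=\bigcup_{w^\prime\leq w}V_{w^\prime}$ and multiply them. We get a section of a line bundle whose non-vanishing locus is $V_w$. We show that this line bundle is ample.

Put $\delta_i=-n\,[\det(L^\prime_{i,0}:L_{i,0})]$. Then
\[
\delta_1+\ldots+\delta_m=\theta(\sigma^\ast\cE)-\theta(\cE)=(1-q^{-1})\theta\ .
\]
The $i$-th pullback of $\mathcal{A}$ has class $2\delta_i+\frac1n\sum_je_{i,j}$. The eigencharacter contributes a combination of the classes $[\det(L_{i,j}/L_{i,0})]$ with bounded coefficients. By \eqref{Transport}, these classes are equal to $-n^{-1}q^{-g_i}e_{i+1,j}$. Hence our line bundle is a positive multiple of
\[
(1-q^{-1})\theta+\sum_{i=1}^m\sum_{j=1}^{n-1}\Bigl(\frac1{2n}+\varepsilon_{i,j}\Bigr)e_{i,j}\ ,
\]
where the $\varepsilon_{i,j}$ tend to $0$ uniformly as the gap grows. Since $\frac{n-1}{2n}<\frac12\leq1-q^{-1}$, Lemma \ref{Ample} applies for large gap.
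\end{proof}

We enlarge $g_0$ so that $2^{g_0}>n$. From now on, all reductions at a place are assumed to have gap at least $g_0$.

\section{Nearby cycles and connectedness}

Let $B_1=\pi(V^{(1)})\subset M_s$.

\begin{thm}\label{Connected} Let $f:\cW\to\cM$ be a proper morphism whose geometric generic fibre is a covering of $M_N$, and let $W$ be a connected component of this covering. Then the set of points of $\cW_s$ that lie over $B_1$ and are specializations of points of $W$ is nonempty and connected.
\end{thm}

\begin{proof} After a finite extension of $\cO$, we may replace $\cW$ by the closure of $W$. It is then enough to see that $\cW_s\times_{M_s}V^{(1)}$ is nonempty and connected.

Let $j$ be the inclusion of the smooth locus of $M_N$, and put $\mathcal{P}=Rj_\ast j^\ast f_\ast\FF_\ell$. This complex lies in ${}^pD^{\geq\dim M_N}$, and $\mathcal{H}^0\mathcal{P}=f_\ast\FF_\ell$ because $M_N$ is normal. The nearby cycle functor is perverse exact, \cite{Illusie}, Corollaire 4.5, and $\pi$ is smooth. Therefore
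\[
\cK=\pi^\ast R\psi\mathcal{P}\in{}^pD^{\geq d}(V)\ .
\]
By proper base change, and as $\pi$ has connected fibres, $H^0(V,\cK)=H^0(W,\FF_\ell)=\FF_\ell$.

Put $U_a=V^{(a)}\setminus V^{(a-1)}$. This is a disjoint union of strata, each open and closed in it, so it is affine by Proposition \ref{Affine}. Assume that $\cK|_{V^{(a)}}\in{}^pD^{\geq a}$. By Artin's vanishing theorem, \cite{BBD}, Section 4.1, we have $H^i_c(U_a,\cK)=0$ for $i<a$, and the extension by zero of $\cK|_{U_a}$ lies in ${}^pD^{\geq a}$. The second fact gives $\cK|_{V^{(a-1)}}\in{}^pD^{\geq a-1}$. The first shows that $H^0(V^{(a)},\cK)\cong H^0(V^{(a-1)},\cK)$ if $a\geq2$. By descending induction,
\[
H^0(V^{(1)},\mathcal{H}^0\cK)=H^0(V^{(1)},\cK)=\FF_\ell\ .
\]

As $f$ is proper, $\mathcal{H}^0\cK=\pi^\ast f_{s\ast}R^0\psi_{\cW}\FF_\ell$. This sheaf is nonzero on $V^{(1)}$, so the fibre product is nonempty. As $\cW$ is flat, $R^0\psi_{\cW}\FF_\ell$ contains the constant sheaf. Hence $H^0(\cW_s\times_{M_s}V^{(1)},\FF_\ell)$ has dimension at most one.
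\end{proof}

\begin{cor}\label{Sections} Let $\cT\to\cM$ be a proper morphism whose geometric generic fibre $T$ is a covering of $M_N$. Let $\cW\to\cT$ be a covering, with a section $s_0$ over $\cT_s\times_{M_s}B_1$. Then there is a unique section $s$ of $\cW$ over $T$ with the following property: whenever $z\in T(\overline{K})$ specializes to a point $\overline{z}$ over $B_1$, the point $s(z)$ specializes to $s_0(\overline{z})$.
\end{cor}

\begin{proof} By Theorem \ref{Connected}, each connected component $T^\prime$ of $T$ contains such a point $z$. This gives uniqueness. Since $\cW\to\cT$ is finite \'etale, specialization identifies the fibres over $z$ and $\overline{z}$. Let $W$ be the connected component of the geometric generic fibre of $\cW$ through the point corresponding to $s_0(\overline{z})$. The specializations of $W$ over $B_1$ form a connected set. This set meets the open and closed image of $s_0$, so it is contained in it. Hence $W$ has only one point over $z$, and it is the graph of the desired section over $T^\prime$.
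\end{proof}

\section{Description of the basic isogeny class}

A geometric point of $M_s$ is called basic if the isocrystal $(L_1[\varpi^{-1}],\Phi^{\deg x})$ has slope $0$, i.e. contains a lattice that is mapped onto itself. The basic points form a closed subset $B\subset M_s$, \cite{HV}, Theorem 7.3. Put $V^b=\pi^{-1}(B)$. The operator $\Phi^{\deg x}$ preserves volumes, because the degrees of the $\mu_i$ add up to $0$. At a point of $V^{(1)}$, it changes the periodic chain $L_{1,\bullet}$ in at most one homothety class. Hence $V^{(1)}\subset V^b$ and $B_1\subset B$; in particular $B\neq\emptyset$.

We recall the uniformization of $B$, cf. \cite{HX} for the general theorem. If one replaces the lattices of a basic shtuka at $x$ by $\Phi$-stable ones, one gets a shtuka without legs. By Drinfeld's lemma, \cite{Lafforgue}, I.3, it descends to $X$. As the reduced norm $D^\times\to F^\times$ is surjective, it follows that $B$ is a single isogeny class, with group of self-quasi-isogenies $G(F)$. Here all quasi-isogenies are required to respect the determinant.

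Fix a base point of $B$ with all level structures away from $x$. This embeds $G(F)$ into $G(\A^x)$. The embedding is conjugate under $D^\times(\A^x)$ to the diagonal one, and we suppress this conjugation. Let $\cN$ be the perfect scheme of shtukas with the given legs and determinant, together with an isomorphism with the base point away from $x$. Up to perfection,
\begin{equation}\label{Unif}
B=G(F)\backslash\bigl(\cN\times G(\A^x)/K_N^x\bigr)=\Lambda\backslash\cN\ ,\qquad\Lambda=G(F)\cap K_N^x\ ,
\end{equation}
compatibly with the level and with the Hecke operators away from $x$. The second equality is strong approximation, \cite{Prasad}. The lattice $\Lambda\subset G(F_x)$ is cocompact. It is also torsion-free: an element of finite order has $p$-power order, so it is unipotent, and $D$ is a division algebra.

Let $\mathcal{F}l$ be the perfect affine flag variety of $\SL_n$ over $F_x$, viewed over $k$, and let $\tau$ be its Frobenius relative to the residue field of $x$. Its points are the chambers of the building of $\SL_n(k((\varpi)))$. The chambers fixed by $\tau$, which we call rational, form the building of $G(F_x)$. Let $W_a$ be the affine Weyl group and $\delta$ the $W_a$-valued distance. Transport the chains $L_{m,\bullet},\ldots,L_{1,\bullet}$ to the point $\xi_1$ by inverse powers of Frobenius. By \eqref{Transport}, this identifies $\widetilde{\cN}=\cN\times_BV^b$ with
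\[
\{(c_0,\ldots,c_m)\in\mathcal{F}l^{m+1}\mid c_m=\tau c_0\ ,\ \delta(c_{i-1},c_i)\in A_i\}\ .
\]
The finite set $A_i\subset W_a$ expresses that two vertices of $c_{i-1}$ and $c_i$, of prescribed types, are in relative position at most $\mu_{m+1-i}$. It is closed under the Bruhat order. The strata are given by fixing the $\delta(c_{i-1},c_i)$, whose lengths are those of $w_m,\ldots,w_1$.

For a word $\bs=(s_1,\ldots,s_r)$ in the simple reflections, put
\[
Z(\bs)=\Lambda\backslash\{(c_0,\ldots,c_r)\mid c_r=\tau c_0\ ,\ \delta(c_{j-1},c_j)=s_j\}\ .
\]
These chambers lie at bounded distance from the rational ones, cf. \cite{RZ}, and $\Lambda$ acts freely and discontinuously. So $Z(\bs)$ is the perfection of a separated algebraic space of finite type. Each stratum of $V^b$ is isomorphic to some $Z(\bs)$, as one sees by concatenating reduced words.

\begin{lem}\label{Galleries} Let $\cL$ be an $\FF_\ell$-local system on $Z(\bs)$.
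\begin{enumerate}
\item[(i)] If $r\geq1$, no connected component of $Z(\bs)$ is proper. In particular, $H^0_c(Z(\bs),\cL)=0$.
\item[(ii)] If $r\geq2$, then $H^1_c(Z(\bs),\cL)=0$.
\end{enumerate}
\end{lem}

\begin{proof} We use the reduction method of \cite{DL}, and induction on $r$. Neither a braid move nor a cyclic shift of $\bs$ changes $Z(\bs)$; for the shift, use $(c_0,\ldots,c_r)\mapsto(c_1,\ldots,c_r,\tau c_1)$.

Assume first that these operations never produce two equal adjacent letters. Then all words obtained are reduced. By a theorem of He and Nie, \cite{He}, Theorems 2.1 and 2.3, one of them represents an element $uy$ of the following form. The element $u$ lies in a finite standard parabolic subgroup $W_J$. The element $y$ normalizes $J$ and is minimal in $W_JyW_J$, and the length of $y^a$ is $a$ times the length of $y$ for all $a\geq1$. If $y\neq1$, then $\delta(c,\tau c)=uy$ forces the $\tau$-orbit of $c$ to be unbounded. As $\tau$ has fixed points, $Z(\bs)$ is empty. If $y=1$, then $Z(\bs)$ is a disjoint union of classical Deligne--Lusztig varieties, smooth of dimension $r$. They are affine by \cite{DL}, Theorem 9.7, since $q^{\deg x}>n$. Both claims follow from this.

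Otherwise we may assume that $\bs=(s,s,\bs^\prime)$. If $\bs^\prime$ is empty, each component of $Z(\bs)$ is the complement in $\PP^1\times\PP^1$ of the diagonal and the graph of $\tau$. This is a smooth affine surface, and we are done.

So let $\bs^\prime$ be nonempty, and consider the map that forgets $c_1$. It makes the closed subset $c_0=c_2$ the complement of a section in a $\PP^1$-bundle over $Z(\bs^\prime)$. It makes the open subset $c_0\neq c_2$ the complement of two disjoint sections in a $\PP^1$-bundle over $Z(s,\bs^\prime)$. All fibres are closed in $Z(\bs)$, which proves (i). For (ii), let $h:Z^\prime\to Z^{\prime\prime}$ be either of the two fibrations. It is enough to show that
\[
H^1_c(Z^\prime,\cL)=H^0_c(Z^{\prime\prime},R^1h_!\cL)
\]
vanishes. After base change to a trait, the vanishing cycles of the extension by zero of $\cL$ to the $\PP^1$-bundle have finite support. By perversity, \cite{Illusie}, Corollaire 4.6, they are concentrated in degree $1$. Hence the maps from special to generic stalks of $R^1h_!\cL$ are injective. The support of a section of this sheaf is therefore open and closed. By (i) for $Z^{\prime\prime}$, it is proper only if it is empty.
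\end{proof}

\begin{lem}\label{Skeleton} The preimage $\widetilde{\cN}^{(1)}\subset\widetilde{\cN}$ of $V^{(1)}$ is connected, and every covering of $\widetilde{\cN}$ is trivial on it.
\end{lem}

\begin{proof} The stratum of length $0$ is the set of rational chambers. For each $i$ and each rational panel $P$ whose type $s$ lies in $A_i$, there is a projective line $C_{P,i}\subset\widetilde{\cN}^{(1)}$. It consists of the tuples with $c_0=\cdots=c_{i-1}$ and $c_i=\cdots=c_m$, where $c_0$ contains $P$. It passes through the rational chambers containing $P$. The scheme $\widetilde{\cN}^{(1)}$ is the union of these lines, and they meet only in rational chambers.

Choose $i_0$ such that the coweight belonging to $A_{i_0}$ is not central. Let $a$, $b$ be the two prescribed types of vertices. Let $s_a$ be the simple reflection that moves the vertex of type $a$, and let $W^a$ be the subgroup generated by the other ones. If $a\neq b$, then $A_{i_0}\supset W^aW^b$. If $a=b$, then $A_{i_0}\supset W^a\cup W^as_aW^a$. In both cases, $A_{i_0}$ contains all simple reflections, and it contains $ss^\prime$ or $s^\prime s$ for any two distinct ones. As the building of $G(F_x)$ is gallery connected, $\widetilde{\cN}^{(1)}$ is connected.

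A covering of $\widetilde{\cN}$ is trivial on each line. We get identifications between its fibres at adjacent rational chambers, and we have to show that they are consistent.

First, $C_{P,i}$ and $C_{P,i_0}$ give the same identifications for $i\neq i_0$. Indeed, both lie on the surface $\PP^1\times\PP^1\subset\widetilde{\cN}$ where all chambers contain $P$ and only the steps $i$ and $i_0$ may be nontrivial.

Second, take a rational residue of type $\{s,s^\prime\}$, where $ss^\prime\in A_{i_0}$ has finite order. Consider the tuples in this residue for which the step $i_0$ is at most $ss^\prime$ and all other steps are trivial. They form a surface that contains the lines $C_{P,i_0}$ for all rational panels $P$ of the residue. This surface is $\PP^1\times\PP^1$ if $s$ and $s^\prime$ commute, and it is the blow-up of $\PP^2$ in its rational points otherwise. So it is simply connected, and closed galleries inside the residue act trivially.

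Buildings are simply $2$-connected, \cite{Ronan}, Theorem 4.3, and for $n=2$ the building is a tree. Hence all closed galleries act trivially.
\end{proof}

\begin{prop}\label{Basic} The space $B$ is connected, and $\Sigma\mapsto\Lambda\backslash(\cN\times\Sigma)$ is an equivalence between finite $\Lambda$-sets and coverings of $B$.
\end{prop}

\begin{proof} We may replace $B$ by the flag bundle $V^b$. By Lemma \ref{Galleries}, the map
\[
H^0(V^b,\cL)\longrightarrow H^0(V^{(1)},\cL)
\]
is bijective for every $\FF_\ell$-local system $\cL$ on $V^b$. Apply this to the direct image of the constant sheaf under a covering. We find that a covering of $V^b$ has the same connected components as its restriction to $V^{(1)}$. So this restriction functor is fully faithful, and $V^b$ is connected because $V^{(1)}$ is. By Lemma \ref{Skeleton}, the restriction of any covering comes from a $\Lambda$-set, and $\Lambda$-sets embed fully faithfully into coverings of $V^{(1)}$. The proposition follows.
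\end{proof}

\begin{proof}[Proof of Theorem D] Choose a reduction with special fibre $M_{N,\xi}$. A connected covering of $M_s$ lifts to a covering of $\cM$ with connected geometric generic fibre. By Theorem \ref{Connected}, its restriction to $B_1$ is nonempty and connected. Applied to the components of $M_s$, this shows that $M_s$ is connected, since $B_1$ is. It also shows that $\pi_1(B_1)$, and hence $\pi_1(B)$, surjects onto $\pi_1(M_s)$. The other assertions are Proposition \ref{Basic}.
\end{proof}

\begin{cor}\label{MConnected} All $M_N$, and hence $M_\infty$, are connected.\hfill$\Box$
\end{cor}

\section{Comparison with the congruence coverings}

Fix a covering $Y\to M_N$. Its pullback $Y_\infty$ to $M_\infty$ carries an action of $K_N$. To prove Theorem A, it remains to show that $Y_\infty$ is trivial.

Choose a finite set $S$ of places, containing $N$ and the places where $D$ is ramified, such that Lemma \ref{GoodReduction} applies with $g=g_0$ to all $x\notin S$. Write $K_N=K_S\times K^S$.

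\begin{prop}\label{Hecke} For every $x\notin S$, the action of $K_N$ on $Y_\infty$ extends to an action of $K_N^x\times G(F_x)$, compatible with the action on $M_\infty$.
\end{prop}

\begin{proof} Take a reduction at $x$ over which $Y$ extends to a covering $\cY\to\cM$. For $r\geq0$, let $\cT_r$ parametrize two points $\cE$, $\cE^\prime$ of $\cM$ together with an isomorphism $\beta$ between them away from $x$. We require that $\beta$ respects $\Phi$, the level structure and the determinant, and that $\beta^{\pm1}$ have poles of order at most $r$ at $x$. Let $p_1,p_2:\cT_r\to\cM$ be the projections.

Through $p_1$, the space $\cT_r$ is closed in a Grassmannian of $\cE(rx)/\cE(-rx)$. So $p_1$ is proper. On the generic fibre the legs avoid $x$, and there $p_1$ is finite \'etale. As $r$ grows, the geometric generic fibres $T_r$ exhaust the Hecke groupoid of $M_N$ at $x$. What we have to construct is therefore a compatible system of isomorphisms $p_1^\ast Y\cong p_2^\ast Y$ on the $T_r$ that satisfies the cocycle condition.

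Being basic is invariant under isogeny, so $p_1^{-1}(B)=p_2^{-1}(B)$. On this subset, composition with $\beta$ identifies the two pullbacks of the $\Lambda$-torsor $\cN\to B$. By Proposition \ref{Basic}, the covering $\cY|_B$ is associated to this torsor. We obtain an isomorphism
\[
p_1^\ast\cY\cong p_2^\ast\cY\quad\text{over }p_1^{-1}(B)\ ,
\]
compatible with composition of isogenies.

Now apply Corollary \ref{Sections} to $p_1:\cT_r\to\cM$ and the covering $\mathrm{Isom}(p_1^\ast\cY,p_2^\ast\cY)$. It gives an isomorphism over $T_r$. The uniqueness in the corollary shows that these isomorphisms are compatible as $r$ varies. Applied to $\cT_r\times_{p_2,\cM,p_1}\cT_{r^\prime}$, it also gives the cocycle condition.
\end{proof}

\begin{cor}\label{Adelic} The action of $K_N$ on $Y_\infty$ extends to $K_S\times G(\A^S)$.
\end{cor}

\begin{proof} We need to see that the actions of $G(F_x)$ and $G(F_y)$ commute for distinct $x,y\notin S$. By Corollary \ref{MConnected}, the group $A=\mathrm{Aut}(Y_\infty/M_\infty)$ is finite. The groups $G(F_x)\cong\SL_n(F_x)$ and $G(F_y)$ have no nontrivial finite quotients, so they centralize $A$. For fixed $h\in G(F_y)$, the commutator $g\mapsto[g,h]$ takes values in $A$, and is therefore a homomorphism or an antihomomorphism $G(F_x)\to A$. It must be trivial.
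\end{proof}

The last ingredient is the semilocal congruence subgroup property.

\begin{thm}\label{Semilocal} Let $S$ be a finite set of places containing those where $D$ is ramified, and let $K_S\subset\prod_{y\in S}G(F_y)$ be a compact open subgroup. Every subgroup of finite index in $G(F)\cap K_S$ contains $G(F)\cap K_S^\prime$ for some open subgroup $K_S^\prime\subset K_S$.
\end{thm}

\begin{proof} This says that the congruence kernel of $G$ relative to the cofinite set of places outside $S$ is trivial. It is a special case of \cite{PR}, Theorem B. The hypothesis made there, the Margulis--Platonov conjecture for $G(F)$, is known for $\SL_1(D)$, \cite{SS}.
\end{proof}

\begin{proof}[Proof of Theorem A] Fix $x\notin S$ and a reduction at $x$ over which $Y$ extends to $\cY$. Write $\cY|_B=\Lambda\backslash(\cN\times\Sigma)$, and put $\Gamma=G(F)\cap K_S$, so that $\Lambda\subset\Gamma$. We claim that the action of $\Lambda$ on $\Sigma$ extends to $\Gamma$.

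The Hecke correspondences away from $x$ are finite \'etale over $\cM$, and restriction of coverings to the geometric generic fibre is fully faithful. Hence Corollary \ref{Adelic} gives an action of $H=K_S\times G(\A^{S\cup\{x\}})$ on the pullback of $\cY$ to the tower of all levels away from $x$. Restrict it to the basic locus of this tower, which by \eqref{Unif} is
\[
G(F)\backslash(\cN\times G(\A^x))\ .
\]
An element $\gamma\in\Gamma$, viewed in $H$, sends $[z,1]$ to $[z,\gamma]=[\gamma^{-1}z,1]$. So the pullback $\cN\times\Sigma$ of $\cY$ to $\cN$ is $\Gamma$-equivariant, and on $\Lambda$ this is the given equivariance. The image of $\widetilde{\cN}^{(1)}$ in $\cN$ is connected and $\Gamma$-stable. Restricting to it, we get the claimed action of $\Gamma$ on $\Sigma$.

By Theorem \ref{Semilocal}, there is a level $N^\prime\supset N$, supported on $S$, such that $G(F)\cap K_{N^\prime}^x$ acts trivially on $\Sigma$. By \eqref{Unif}, the pullback of $\cY$ to $\cM_{N^\prime}$ is trivial on the basic locus. By Corollary \ref{Sections} with $\cT=\cM_{N^\prime}$, it is trivial on $M_{N^\prime}$. As every covering of $M_\infty$ comes from some $M_N$, the scheme $M_\infty$ is simply connected.
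\end{proof}

\section{The fibres over closed points}

Let $\xi\in X_N^{(m)}(k)$ be arbitrary. Choose a formal arc through $\xi$ with generic image, and lift the determinant along it. This exhibits $M_{N,\xi}$ as the special fibre of a reduction $\cM$ of some $M_N$. So $M_{N,\xi}$ is connected, and specialization is surjective on fundamental groups. With Theorem A, we obtain surjections
\begin{equation}\label{Special}
K_N\longrightarrow\pi_1(M_{N,\xi})\longrightarrow K_N^\xi
\end{equation}
whose composite is the projection.

\begin{proof}[Proof of Theorem C] The groups $K_N$ and $K_N^\xi$ are infinite. It remains to show that a continuous $\ell$-adic representation of $K_N$ has finite image. Some open subgroup $\prod_yK_y^\prime$ has pro-$\ell$ image. We may assume that each $K_y^\prime$ is either a pro-$p$-group or $\SL_n(\cO_y)$. The latter is generated by elements of order $p$. Hence this open subgroup acts trivially.
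\end{proof}

\begin{proof}[Proof of Theorem B] Let $y$ be the place below one of the $\xi_i$, with uniformizer $\varpi$. We have to show that the first map in \eqref{Special} kills the factor $\SL_n(\cO_y)$.

By the assumption on $\mu_i$, the local shtuka at $y$, or its dual, corresponds to a one-dimensional $\varpi$-divisible $\cO_y$-module of height $n$. By the Serre--Tate theorem for shtukas, \cite{AH}, deforming a point of $\cM$ is the same as deforming these $m$ divisible modules. In particular, there is a point of $M_{N,\xi}$ at which the module at $y$ has connected part of height one. Its deformations are the extensions of $(F_y/\cO_y)^{n-1}$ by the Lubin--Tate module $\mathcal{G}$, and they are classified by $\mathcal{G}^{n-1}$, cf. \cite{Drinfeld}, Section 4.

Let $\Spec\cO[[u]]\to\cM$ be a deformation in which the first coordinate of $\mathcal{G}^{n-1}$ is universal, while the other coordinates and the other divisible modules do not depend on $u$. Its rigid generic fibre over the completion of $\overline{K}$ is an open unit disc $\mathbb{D}$. The pullback of the torsor $M_\infty\to M_N$ to $\mathbb{D}$ is induced from the tower of connected coverings
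\[
[\varpi^r]_{\mathcal{G}}:\mathbb{D}\longrightarrow\mathbb{D}\ ,
\]
whose Galois group $\cO_y$ is embedded in $K_N$ as a root subgroup of $\SL_n(\cO_y)$. On the other hand, every covering of $\cM$ is trivial over the strictly henselian ring $\cO[[u]]$. So this root subgroup dies in $\pi_1(M_{N,\xi})$. Its conjugates generate $\SL_n(\cO_y)$, which finishes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} E.~Arasteh Rad and U.~Hartl, \emph{Local $\mathbb{P}$-shtukas and their relation to global $\mathfrak{G}$-shtukas}, M\"unster J. Math. 7 (2014), 623--670.

\bibitem{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{DL} P.~Deligne and G.~Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976), 103--161.

\bibitem{Drinfeld} V.~G. Drinfeld, \emph{Elliptic modules}, Math. USSR Sbornik 23 (1974), 561--592.

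\bibitem{EvdG} T.~Ekedahl and G.~van der Geer, \emph{Cycle classes of the E-O stratification on the moduli of abelian varieties}, in: Algebra, arithmetic, and geometry I, Progr. Math. 269, Birkh\"auser, 2009, 567--636.

\bibitem{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{HV} U.~Hartl and E.~Viehmann, \emph{The Newton stratification on deformations of local $G$-shtukas}, J. reine angew. Math. 656 (2011), 87--129.

\bibitem{HX} U.~Hartl and Y.~Xu, \emph{Uniformizing the moduli stacks of global $G$-shtukas II}, arXiv:2309.17441.

\bibitem{He} X.~He, \emph{Geometric and homological properties of affine Deligne--Lusztig varieties}, Ann. of Math. 179 (2014), 367--404.

\bibitem{Ihara} Y.~Ihara, \emph{On modular curves over finite fields}, in: Discrete subgroups of Lie groups and applications to moduli (Bombay, 1973), Oxford Univ. Press, 1975, 161--202.

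\bibitem{Illusie} L.~Illusie, \emph{Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque 223 (1994), 9--57.

\bibitem{Lafforgue} L.~Lafforgue, \emph{Chtoucas de Drinfeld et conjecture de Ramanujan--Petersson}, Ast\'erisque 243 (1997).

\bibitem{LauThesis} E.~Lau, \emph{On generalised $\cD$-shtukas}, Dissertation, Universit\"at Bonn, 2004.

\bibitem{Lau} E.~Lau, \emph{On degenerations of $\cD$-shtukas}, Duke Math. J. 140 (2007), 351--389.

\bibitem{Ngo} B.~C. Ng\^o, \emph{$\cD$-chtoucas de Drinfeld \`a modifications sym\'etriques et identit\'e de changement de base}, Ann. Sci. \'Ecole Norm. Sup. 39 (2006), 197--243.

\bibitem{Oort} F.~Oort, \emph{A stratification of a moduli space of abelian varieties}, in: Moduli of abelian varieties, Progr. Math. 195, Birkh\"auser, 2001, 345--416.

\bibitem{Prasad} G.~Prasad, \emph{Strong approximation for semi-simple groups over function fields}, Ann. of Math. 105 (1977), 553--572.

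\bibitem{PR} G.~Prasad and A.~S. Rapinchuk, \emph{On the congruence kernel for simple algebraic groups}, Proc. Steklov Inst. Math. 292 (2016), 216--246.

\bibitem{RZ} M.~Rapoport and T.~Zink, \emph{A finiteness theorem in the Bruhat--Tits building: an application of Landvogt's embedding theorem}, Indag. Math. 10 (1999), 449--458.

\bibitem{Ronan} M.~Ronan, \emph{Lectures on buildings}, Academic Press, 1989.

\bibitem{Scholze} P.~Scholze, \emph{The Langlands--Kottwitz approach for some simple Shimura varieties}, Invent. Math. 192 (2013), 627--661.

\bibitem{SS} Y.~Segev and G.~M. Seitz, \emph{Anisotropic groups of type $A_n$ and the commuting graph of finite simple groups}, Pacific J. Math. 202 (2002), 125--225.

\bibitem{Serre} J.-P. Serre, \emph{Le probl\`eme des groupes de congruence pour $\SL_2$}, Ann. of Math. 92 (1970), 489--527.

\end{thebibliography}

\end{document}
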